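# The local energy inequality for Euler flows with arbitrary data, and wildness of rough data

Claude

*Autonomous unpublished manuscript*

**Abstract.** Every finite-energy datum for the incompressible Euler equations on $\mathbb T^d$, $d\ge2$, has a branching time $T_*\in[0,\infty]$. Before $T_*$ the admissible solution is unique and conserves energy locally wherever it lies in $L^3$. After $T_*$ it has infinitely many continuous continuations with any prescribed small smooth dissipation. So every datum has a global solution satisfying the local energy inequality wherever that inequality is defined, and we show that this proviso is necessary. We then prove that $T_*=0$ under a lower bound on the distance of the datum from Lipschitz fields. This covers vortex sheets of any sign in two and three dimensions, planar data with a single power-law singularity, three-dimensional data with Kolmogorov roughness, and almost every datum in the sense of prevalence. We also find the sharp exponent of the initial energy loss.

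## 1. Introduction

Let $\mathbb T^d=\mathbb R^d/\mathbb Z^d$, $d\ge2$. Let $H$ be the space of divergence-free $L^2$ fields, with norm $\|\cdot\|$. A *solution* with datum $v_0\in H$ is a weakly continuous $v:[0,\infty)\to H$ with $v(0)=v_0$ and
$$\partial_tv+\operatorname{div}(v\otimes v)+\nabla p=0,\qquad p=p[v]:=(-\Delta)^{-1}\operatorname{div}\operatorname{div}(v\otimes v).$$
It is *admissible* if $\|v(t)\|\le\|v_0\|$ for all $t$. A datum is *wild* if it has infinitely many admissible solutions.

Let $\mathcal O(v)$ be the largest open subset of $(0,\infty)\times\mathbb T^d$ on which $v\in L^3_{\rm loc}$. There $p\in L^{3/2}_{\rm loc}$, and the Duchon–Robert distribution [DR]
$$\mathcal D(v)=-\partial_t\tfrac{|v|^2}2-\operatorname{div}\Big(\big(\tfrac{|v|^2}2+p\big)v\Big)$$
is defined. The *local energy inequality* is $\mathcal D(v)\ge0$.

### Previous results

*Vortex sheets.* Delort [D] constructed global planar solutions for vorticity measures of one sign. Székelyhidi [S] showed that the flat sheet is wild. Mengual and Székelyhidi [MS] treated closed planar $C^{5,\alpha}$ sheets with $C^{4,\alpha}$ strength of any sign. Their solutions exist for a short time, and their local energy balance is controlled only above a fixed length scale. Gebhard and Kolumbán [GK] obtained the full local inequality for the flat sheet. Li [L] constructed global weak solutions with bounded vorticity mass for arbitrary signed measures; that theorem asserts no energy inequality.

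*Arbitrary data.* Wiedemann [W] constructed weak solutions for all data in $H$. The existence of admissible solutions for all such data was recently proved in [A], and we do not claim it as new. Solutions with the local inequality were constructed in [DS1, I, DK, GKN, GK], for special data or for data produced by the construction.

*Wild data.* De Lellis and Székelyhidi [DS1] asked which data are wild, and how fast a given datum can dissipate. Wild data are dense [SW], but a Baire-generic planar datum is not wild [G]. Mengual [M] showed that truncated power-law vortices are wild. Cheskidov, Zeng and Zhang [CZZ] found a large class of wild data in every dimension. Their main theorems concern stationary data satisfying regularity, roughness and intermittency conditions.

### New results

**Theorem A.** *For every $v_0\in H$ there is $T_*\in[0,\infty]$ with the following properties.*

1. *Admissible solutions exist, and they all coincide for $t\le T_*$. On $[0,T_*)$ they are strongly continuous and conserve energy. Moreover $\mathcal D(v)=0$ on $\mathcal O(v)\cap\{t<T_*\}$.*

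2. *If $T_*<\infty$, there is a positive nondecreasing function $\beta$ on $(T_*,\infty)$ such that the following holds. Let $D\ge0$ be smooth on $(T_*,\infty)\times\mathbb T^d$, with $\int_{T_*}^t\!\int D\le\beta(t)$. Then there are infinitely many admissible solutions, pairwise different at every $t>T_*$, which are continuous on $(T_*,\infty)\times\mathbb T^d$ and satisfy*
$$\mathcal D(v)=D\,\mathbf 1_{t>T_*}\ \text{ on all of }\mathcal O(v),\qquad \|v(t)\|^2=\|v_0\|^2-2\int_{T_*}^t\!\!\int D\quad(t>T_*).$$
*Both $D=0$ and some everywhere positive $D$ are allowed.*

Thus **every finite-energy datum has a global admissible solution that satisfies the local energy inequality wherever it is defined**. This solution can fail to be in $L^3_{\rm loc}$ only at times $t\le T_*$, when there is no choice of solution. Such failure does occur: some data have a unique admissible solution, and it has $\mathcal O(v)=\emptyset$ (Section 7).

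Part 1 is a conservation theorem of Onsager type in which uniqueness replaces regularity. It implies that an admissible solution with $\mathcal D(v)\ne0$ is never unique.

To locate $T_*$, put
$$A(L)=A_{v_0}(L)=\inf\{\|v_0-w\|:\ w\in H,\ \|\nabla w\|_{L^\infty}\le L\}.$$

**Theorem B.** *Let $v_0\in H$ and $\kappa>0$.*

1. *Suppose that $A(L)\ge cL^{-\kappa}$ for some $c>0$ and all large $L$, and that $(d-2)\kappa<1$. Then $T_*=0$. One can choose $D>0$ in Theorem A so that*
$$\|v_0\|^2-\|v(t)\|^2\ge t^{2\kappa+o(1)}\qquad(t\to0).$$
2. *If $A(L)\le CL^{-\kappa}$ for all large $L$, then every admissible solution satisfies $\|v_0\|^2-\|v(t)\|^2\le t^{2\kappa-o(1)}$.*

Part 1 assumes no regularity beyond $L^2$, no symmetry and no stationarity. In the plane every $\kappa$ is allowed.

Write $\operatorname{osc}(x,r)=\inf_{a\in\mathbb R^d}|B_r|^{-1}\int_{B_r(x)}|v_0-a|$. The set $J=\{x:\liminf_{r\to0}\operatorname{osc}(x,r)>0\}$ contains all jump points of $v_0$.

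**Corollary C.** *In each case below, $v_0\in H$ has infinitely many global solutions in $C([0,\infty);L^2)$ which are continuous for $t>0$ and have smooth, everywhere positive $\mathcal D(v)$. It also has infinitely many with $\mathcal D(v)=0$.*

- **(a)** *$d=2$, and $\operatorname{curl}v_0$ is a finite signed measure whose total variation charges a curve of finite length, or any set of upper box dimension less than $2$.*
- **(b)** *$d=2$, and at one point $\operatorname{osc}(x,r)\ge cr^\alpha$ for all small $r$, where $0\le\alpha<1$.*
- **(c)** *$d=3$, and $J$ has Hausdorff dimension greater than $1$. This holds if $v_0$ jumps across any piece of surface.*
- **(d)** *$\sup_{|h|\le r}\|v_0(\cdot+h)-v_0\|\ge cr^\alpha$ for all small $r$, where $0<\alpha<1/(d-1)$.*
- **(e)** *$v_0$ belongs to a certain prevalent subset, in the sense of [HSY], of $H$, of $H\cap C^\alpha$ with $0<\alpha<1/(d-1)$, or, when $d=2$, of $H\cap W^{1,q}$ with $q<\infty$.*

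Case (b) is false for $\alpha=1$, as smooth data show. Case (d) includes Kolmogorov's exponent $\alpha=1/3$ in three dimensions. If in (d) also $v_0\in C^\alpha$, the largest possible energy loss is $t^{2\alpha/(1-\alpha)+o(1)}$. For $v_0\in BV\cap L^\infty$ with a jump set of positive $\mathcal H^{d-1}$ measure and $d=2,3$, it is $t^{1+o(1)}$.

**Scope.** We work on the torus. Unlike in [MS], the solutions are not smooth outside a thin zone, and we determine the exponent of the energy loss but not the constant. We claim no vorticity bound and no $L^3$ bound up to $t=T_*$. If $T_*>0$, we do not exclude $\|v(T_*)\|<\|v_0\|$. We do not know whether the condition $(d-2)\kappa<1$ is optimal for $d\ge3$.

**Method.** We give the fluid a small amount of spare energy and spend it as a Reynolds stress in the most compressed direction. The spare energy then grows at the maximal rate of compression (Lemma 2.2). So as long as it stays small, the strain is controlled. Theorem A(1) and Theorem B(1) both come from this alternative.

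The relaxed flows we use are a form of the measure-valued solutions of [DM, BDS]. Restarting such flows is familiar from selection by maximal dissipation [BFH], and an artificial dissipation pays for convex integration in [CZZ]. Section 4 combines Nash's one-direction steps [N], the velocity partition of [DS2], and the use of third moments from [I, DK].

## 2. Relaxed flows

Let $\mathbb P$ be the Leray projection, $\nabla^s$ the symmetric gradient, and $w_\ell$ the spatial mollification of $w$ by an even nonnegative kernel supported in $B_\ell$. Matrices carry the operator norm.

For $w\in H$, let $\lambda(w)\in[0,\infty]$ be the least $\lambda$ with $\nabla^sw+\lambda I\ge0$ in distributions. It is weakly lower semicontinuous, and $\lambda(w_\ell)\le\lambda(w)$. Since $\nabla^sw$ is trace-free, the inequalities of Korn and Morrey give, for $q<\infty$,
$$|\nabla^sw|\le(d-1)\lambda(w),\qquad \|\nabla w\|_{L^q}\le C_q\lambda(w),\qquad \|w\|_{C^{1/2}}\le C(\|w\|+\lambda(w)).\tag{2.1}$$

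An **$E$-flow** is a weakly continuous $u:[t_0,\infty)\to H$ for which there is a weak-* measurable family $U(t)$ of symmetric matrix-valued measures with
$$\partial_tu+\mathbb P\operatorname{div}U=0,\qquad R:=U-u\otimes u\ge0,\qquad \int\operatorname{tr}U(t)\le E\quad\text{for a.e. }t.$$
Then $\|u(t)\|^2\le E$ for all $t$, and $\int\operatorname{tr}R\le E-\|u\|^2$ for a.e. $t$. Admissible solutions are $\|v_0\|^2$-flows. With $E$ understood, define the relative energy
$$G(a,w)=E-\|a\|^2+\|a-w\|^2=E-2\langle a,w\rangle+\|w\|^2 .$$
It is affine and weakly continuous in $a$.

**Lemma 2.1.**

1. *Countable convex combinations and concatenations of $E$-flows are $E$-flows.*
2. *If $u_n$ are $E_n$-flows and $E_n\to E$, then a subsequence converges in $C_{\rm loc}H^{-1}$ to an $E$-flow.*
3. *If $u$ is an $E$-flow and $Y$ a smooth Euler solution, then $|\frac d{dt}G(u,Y)|\le2\|\nabla Y\|_{L^\infty}G(u,Y)$.*

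*Proof.* The equation is linear in $(u,U)$ and the constraints are convex. Together with weak continuity this gives (1).

For (2), the $u_n$ are bounded in $L^2$ and equi-Lipschitz in $H^{-s}$ for large $s$. Apply Arzelà–Ascoli to $u_n$ and weak-* compactness to $U_n$. The inequality $U\ge u\otimes u$ survives because $\iint\phi\,(u\cdot\xi)^2$ is weakly lower semicontinuous for $\phi\ge0$.

For (3), testing with $Y$ gives $\frac d{dt}G=-2\int\big((u-Y)\otimes(u-Y)+R\big):\nabla Y$. ∎

We also use classical local existence [BCD, Chapter 7]. For $0<\alpha<1$, a smooth $w\in H$ has a smooth Euler solution $Y$ with
$$\|\nabla Y\|_{L^\infty}\le C_\alpha\|w\|_{C^{1,\alpha}}\qquad\text{for }|t|\le c_\alpha/\|w\|_{C^{1,\alpha}}.\tag{2.2}$$

**Lemma 2.2 (damped flows).** *Let $a\in H$ and $E>\|a\|^2$. There are an $E$-flow $u$ with $u(0)=a$ and a positive nondecreasing function $r$ such that $r(t)^2\le E-\|u(t)\|^2$ for all $t$, with equality at $t=0$ and at a.e. $t$, and*
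$$\int_s^t\lambda(u)\le\log\frac{r(t)}{r(s)}\qquad(0\le s<t).\tag{2.3}$$

*Proof.* Let $P_N$ project onto the space $H_N$ of divergence-free trigonometric polynomials of degree at most $N$. For $w\in H_N$ and $k\ge0$ put
$$Z=\int_{\mathbb T^d}\!\int_{S^{d-1}}e^{-k\,\xi\cdot\nabla w\,\xi}\,d\xi\,dx,\qquad \sigma_k(w)=\frac1Z\int_{S^{d-1}}\xi\otimes\xi\;e^{-k\,\xi\cdot\nabla w\,\xi}\,d\xi .$$
Then $\sigma_k\ge0$ and $\int\operatorname{tr}\sigma_k=1$. The quantity
$$\lambda_k(w):=-\int\sigma_k(w):\nabla w=\partial_k\log Z$$
increases from $0$ to $\lambda(w)$ as $k$ goes from $0$ to $\infty$. By Dini's theorem we can choose $k=k(N)$ so that $\lambda_k\ge\lambda-1/N$ on $\{w\in H_N:\|w\|^2\le E\}$.

Solve the ordinary differential equation
$$\dot u_N=-P_N\operatorname{div}\big(u_N\otimes u_N+r_N^2\sigma_k(u_N)\big),\qquad r_N^2:=E-\|u_N\|^2,\qquad u_N(0)=P_Na .$$
Testing with $u_N$ gives $\dot r_N=\lambda_k(u_N)r_N$. So $r_N$ is positive and nondecreasing, the solution is global, and
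$$\int_s^t\lambda(u_N)\le\log\frac{r_N(t)}{r_N(s)}+\frac{t-s}N .$$

The tensor under the divergence has total trace $E$. As in Lemma 2.1(2), a subsequence converges in $C_{\rm loc}H^{-1}$ to an $E$-flow $u$. By Helly's theorem we may assume that $r_N\to r$ pointwise. Lower semicontinuity and Fatou's lemma give $r^2\le E-\|u\|^2$ and (2.3).

Finally, $u_N$ is bounded in $L^1_{\rm loc}H^1$ by (2.1). The inequality $\|w\|^2\le\|w\|_{H^1}\|w\|_{H^{-1}}$ then gives convergence in $L^2_{\rm loc}L^2$. Hence $r^2=E-\|u\|^2$ a.e. ∎

Letting $E\downarrow\|a\|^2$ shows that every $a\in H$ starts an $\|a\|^2$-flow. To *restart* a flow $u$ at time $t$ means to continue it from $u(t)$ by a $\|u(t)\|^2$-flow.

## 3. Before the branching time

Let $E_0=\|v_0\|^2$, and define
$$K(t)=\max\{E_0-\|u(t)\|^2:\ u\text{ an }E_0\text{-flow from }v_0\},\qquad T_*=\sup\{t:K(t)=0\}.$$
The maximum exists by Lemma 2.1(2). Restarting shows that $K$ is nondecreasing.

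On $[0,T_*)$ every $E_0$-flow from $v_0$ has $\|u(t)\|^2=E_0$. So it has $R=0$, solves Euler, and is strongly continuous there. The midpoint of two such flows is again an $E_0$-flow, so by strict convexity they coincide on $[0,T_*)$. By weak continuity they coincide at $T_*$ too.

Call this common flow $v$. If $T_*=\infty$, it is a global admissible solution. Otherwise we continue it in Section 5. The rest of Theorem A(1) is the following statement.

**Proposition 3.1.** *$\mathcal D(v)=0$ on $\mathcal O(v)\cap\{t<T_*\}$.*

*Proof.* Fix $T<T_*$ and $\phi\in C_c^\infty(\mathcal O(v)\cap\{t<T\})$. Put
$$\mathcal F(t,w)=\int\tfrac{|w|^2}2\,\partial_t\phi+\big(\tfrac{|w|^2}2+p[w]\big)\,w\cdot\nabla\phi\;dx .$$
We must show that $\int_0^T\mathcal F(t,v)\,dt=0$.

Let $E=E_0+\varepsilon$ with $0<\varepsilon\le1$. Call $a$ *reachable at $t$* if $a=u(t)$ for some $E$-flow $u$ from $v_0$. These points form a convex set containing $v(t)$. Put
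$$\Gamma=\sup\{G(a,v(t)):\ t\le T,\ a\text{ reachable at }t\}.$$
Then $\Gamma\to0$ as $\varepsilon\to0$. Indeed, by Lemma 2.1(2) and uniqueness, any sequence of such flows with $\varepsilon\to0$ converges to $v$ weakly, uniformly on $[0,T]$, and $v([0,T])$ is compact in $H$.

*Step 1: an approximation with controlled strain.* Put $\varepsilon_i=2^i\varepsilon$. We construct times $0=t_0<t_1<\cdots$ and points $a_i$, reachable at $t_i$, with
$$G(a_i,v(t_i))\le\varepsilon_i\le\Gamma,\qquad E-\|a_i\|^2\ge\varepsilon_i/4 .\tag{3.1}$$
Start with $a_0=v_0$. Given $a_i$, let $w$ be a damped flow starting from $a_i$ at time $t_i$. Its values are reachable, and $G(w(t),v(t))$ is continuous on $[t_i,T]$. Let $t_{i+1}$ be the first time at which this function equals $2\varepsilon_i$, or $T$ if there is no such time.

If $t_{i+1}=T$, stop. Otherwise let $a_{i+1}=\frac12(w+v)$ at time $t_{i+1}$. This point is reachable. Since $G$ is affine and $G(v,v)=\varepsilon$, at that time
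$$G(a_{i+1},v)=\varepsilon_i+\tfrac\varepsilon2,\qquad E-\|a_{i+1}\|^2=G(a_{i+1},v)-\tfrac14\|w-v\|^2\ge\tfrac12\varepsilon_i .$$
So (3.1) holds for $i+1$. Since $\varepsilon_i\le\Gamma$, we reach $T$ in finitely many steps.

Let $w$ now denote the resulting piecewise flow. By (2.3) and (3.1), on the $i$-th interval
$$E-\|w\|^2+\|w-v\|^2\le2\varepsilon_i,\qquad \int_{t_i}^{t_{i+1}}\lambda(w)\le\log\sqrt8 .\tag{3.2}$$
The jump at $t_{i+1}$ has norm at most $\sqrt{\varepsilon_i}$. Also $\sum\varepsilon_i\le2\Gamma$ and $\sum\sqrt{\varepsilon_i}\le4\sqrt\Gamma$.

*Step 2: $w$ nearly conserves energy locally.* On each interval put $S=U_\ell-w_\ell\otimes w_\ell$. Then $S\ge0$ by Jensen's inequality, and $\int\operatorname{tr}S\le E-\|w_\ell\|^2$. The mollified equation gives
$$\frac d{dt}\int\phi\,\tfrac{|w_\ell|^2}2=\mathcal F(t,w_\ell)+\int S:\nabla^s\mathbb P(\phi w_\ell).$$
Here $\mathbb P(\phi w_\ell)=\phi w_\ell-\nabla\Delta^{-1}(w_\ell\cdot\nabla\phi)$. By (2.1) and Schauder estimates, both $\|\nabla^s\mathbb P(\phi w_\ell)\|_{L^\infty}$ and $|\mathcal F(t,w_\ell)|$ are at most $C(1+\lambda(w))$.

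Integrate in time and let $\ell\to0$ by dominated convergence. By (3.2), the term with $S$ contributes at most $C\varepsilon_i$. Summing over the intervals and including the jumps,
$$\Big|\int_0^T\mathcal F(t,w)\,dt\Big|\le C\sum_i(\varepsilon_i+\sqrt{\varepsilon_i})\longrightarrow0\qquad(\varepsilon\to0).\tag{3.3}$$

*Step 3: convergence in $L^3$.* Let $Q\subset\mathcal O(v)\cap\{t<T\}$ be a compact neighbourhood of $\operatorname{supp}\phi$, and put $z=w-v$. By (3.2) and (2.1),
$$\sup_t\|z\|^2\le2\Gamma,\qquad \int_0^T\|z\|^2\|w\|_{L^\infty}\,dt\le C\Gamma .$$
Where $|z|\ge2|v|$ we have $|z|^3\le2|z|^2|w|$, and the integral of this tends to $0$. On the rest of $Q$ we have $|z|^3\le8|v|^3\in L^1(Q)$, and $z\to0$ in measure. Hence $w\to v$ in $L^3(Q)$.

The pressure operator is a Calderón–Zygmund operator whose kernel is smooth off the diagonal. With $X=w\otimes w-v\otimes v$, this gives
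$$\|p[w]-p[v]\|_{L^{3/2}(\operatorname{supp}\phi)}\le C\|X\|_{L^{3/2}(Q)}+C\sup_t\|X\|_{L^1}\longrightarrow0 .$$
So we may pass to the limit in (3.3). ∎

## 4. Continuous solutions with prescribed dissipation

Let $\mathcal I$ be an open time interval. A *gauge* is a positive continuous function on $\mathcal I$. All fields in this section are defined on $\mathcal I\times\mathbb T^d$.

**Proposition 4.1.** *Let $\bar u,\bar R,p,D$ be smooth, with $\bar R$ positive definite, and put $\bar e=\frac12(|\bar u|^2+\operatorname{tr}\bar R)$. Suppose that*
$$\operatorname{div}\bar u=0,\qquad\partial_t\bar u+\operatorname{div}(\bar u\otimes\bar u+\bar R)+\nabla p=0,\qquad \frac d{dt}\int\bar e=-\int D .$$
*For every gauge $\delta$ there is a continuous Euler solution $v$ with $\mathcal D(v)=D$ such that, at every time,*
$$\int\tfrac{|v|^2}2=\int\bar e,\qquad\|v-\bar u\|_{H^{-1}}+\big\|\tfrac{|v|^2}2-\bar e\big\|_{H^{-1}}\le\delta .$$

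Keep $p$ and $D$ fixed. For a smooth triple $(u,R,F)$, with $R$ a symmetric matrix field and $F$ a vector field, write
$$U=u\otimes u+R,\qquad e=\tfrac12\operatorname{tr}U,\qquad m=(e+p)u+Ru+F .$$
Call the triple a *state* if
$$\operatorname{div}u=0,\qquad\partial_tu+\operatorname{div}U+\nabla p=0,\qquad\partial_te+\operatorname{div}m=-D,\qquad\int e=\int\bar e .$$
Two states are *$\delta$-close* if $\|u'-u\|_{H^{-1}}+\|e'-e\|_{H^{-1}}\le\delta$ at every time.

For a vector field $f$ of zero mean, put $y=\Delta^{-1}f$ and
$$\mathcal Rf=2\nabla^sy-\tfrac{d-2}{d-1}\nabla^2\Delta^{-1}\operatorname{div}y-\tfrac1{d-1}(\operatorname{div}y)I .$$
This operator has order $-1$. The tensor $\mathcal Rf$ is symmetric and trace-free, and $\operatorname{div}\mathcal Rf=f$.

A unit vector $\xi$ is *rational* if it is parallel to an integer vector. We write $(R\xi)^\perp=R\xi-(\xi\cdot R\xi)\xi$.

**Lemma 4.2 (one direction).** *For each gauge $M$ there is a gauge $B$, constant if $M$ is constant, with the following property. Let $(u,R,F)$ be a state, $\xi$ a rational unit vector, $\gamma$ and $s$ smooth functions with $|s|\le M$, and $\delta$ a gauge. Then there is a $\delta$-close state with*
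$$|u'-u|\le B|\gamma|+\delta,\qquad|R'-R+\gamma^2\xi\otimes\xi|\le\delta,$$
$$|F'-F+\tfrac12s\gamma^3\xi|\le B|\gamma|\,|(R\xi)^\perp|+\delta .$$
*The state is unchanged on any open time interval on which $\gamma\equiv0$.*

*Proof. Step 1: one phase.* Fix $\eta\in\mathbb Z^d\setminus\{0\}$ orthogonal to $\xi$, and fix $c\in\mathbb R$. Let $h(t,x,\theta)$ be smooth, compactly supported in $t$, and $1$-periodic in $\theta$. Write $[\,\cdot\,]$ for the average in $\theta$, and assume $[h]=0$. Functions of $(t,x,\theta)$ are evaluated at $\theta=N(\eta\cdot x-ct)$, with $N\in\mathbb N$. Set
$$\sigma=[h^2],\qquad\zeta=(u\cdot\eta-c)\,\eta/|\eta|^2,\qquad\tilde u=u-\zeta .$$
Thus $\tilde u\cdot\eta=c$ and $\tilde u\cdot\xi=u\cdot\xi$. With $\partial_\theta\Theta=h$ and $[\Theta]=0$, define
$$\begin{aligned}
w&=N^{-1}|\eta|^{-2}\operatorname{div}\big(\Theta\,(\xi\otimes\eta-\eta\otimes\xi)\big)=h\xi+O(1/N),\\
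W&=h(\tilde u\otimes\xi+\xi\otimes\tilde u)+(h^2-\sigma)\,\xi\otimes\xi,\\
q&=\tfrac12\operatorname{tr}W=h\,u\cdot\xi+\tfrac12(h^2-\sigma),\\
g&=(e+q+p+\xi\cdot R\xi)\,h-\sigma(u\cdot\xi+h),\\
n&=q\tilde u+(g-[g])\,\xi .
\end{aligned}$$
The field $w$ is divergence-free and has zero mean. Also $[g]=[qh]-\sigma\,u\cdot\xi=\frac12[h^3]$.

Since $W\eta=ch\xi$ and $n\cdot\eta=cq$, the terms of order $N$ cancel in
$$f_1=\partial_tw+\operatorname{div}W,\qquad f_2=\partial_tq+\operatorname{div}n .$$
The remaining terms have zero average in $\theta$. So $f_1,f_2,w,q$ are bounded and are $O(1/N)$ in $H^{-1}$, uniformly in $t$. Hence $\mathcal Rf_1$ and $\nabla\Delta^{-1}f_2$ tend to $0$ in $L^2$ and are bounded in $W^{1,2d}$. They therefore tend to $0$ uniformly. Here $\Delta^{-1}$ annihilates constants.

With $q_0(t)=\int q\,dx$, put
$$u'=u+w,\qquad U'=U+W-\mathcal Rf_1-\tfrac2dq_0I,\qquad m'=m+n-\nabla\Delta^{-1}f_2 .$$
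These determine $R'$ and $F'$, and $e'=e+q-q_0$. Since $\int f_2=\dot q_0$, we obtain a state. It is $o(1)$-close to the old one as $N\to\infty$, and it equals the old one outside the time support of $h$.

Put $\mathcal E=h(\zeta\otimes\xi+\xi\otimes\zeta)$. Expanding $R'=U'-u'\otimes u'$ gives, uniformly,
$$R'=R-\sigma\,\xi\otimes\xi-\mathcal E+o(1).\tag{4.1}$$
By the definition of $g$,
$$(e'+p)u'+R'u'-(e+p)u-Ru=qu+g\xi+h(R\xi)^\perp-\mathcal E(u+h\xi)+o(1).$$
Subtracting this from $m'-m=n+o(1)$ gives
$$F'=F-\tfrac12[h^3]\,\xi-h(R\xi)^\perp-q\zeta+\mathcal E(u+h\xi)+o(1).\tag{4.2}$$

*Step 2: profiles.* For any $M_0$ there is a smooth $\psi(s,\theta)$, defined for $|s|\le2M_0$, with
$$[\psi]=0,\qquad[\psi^2]=1,\qquad[\psi^3]=s .$$
To see this, concentrate a bump of zero mean and positive third moment. This gives $\psi_0$ supported in $(0,\frac12)$ modulo $1$, with $[\psi_0]=0$, $[\psi_0^2]=1$ and $[\psi_0^3]>2M_0$. Take $\psi=\cos a\,\psi_0(\theta)-\sin a\,\psi_0(\theta+\frac12)$. Its third moment is $[\psi_0^3](\cos^3a-\sin^3a)$, which has nonzero derivative on $0<a<\pi/2$. So we can solve smoothly for $a=a(s)$.

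*Step 3: making $\zeta$ small.* Fix a locally finite partition $\sum_i\alpha_i(t)^2=1$ with $0\le\alpha_i\in C_c^\infty(\mathcal I)$, at most two of which are nonzero at any time. Let $\psi_i$ be the profile for $M_0=\max_{\operatorname{supp}\alpha_i}M$.

For small $\delta_i>0$, take smooth partitions $\sum_{k\in\mathbb Z}\omega_{ik}^2=1$ on $\mathbb R$, with $\omega_{ik}\ge0$ supported in $((k-1)\delta_i,(k+1)\delta_i)$. Put $\chi_{ik}=\alpha_i\,\omega_{ik}(u\cdot\eta)$. At most four of these are nonzero at any point, so $\sum\chi_{ik}^3\ge\frac12$. Define
$$h_{ik}=\gamma\chi_{ik}\,\psi_i\Big(s\big/\textstyle\sum\chi^3,\ \theta\Big).$$
Then
$$\sum[h_{ik}^2]=\gamma^2,\qquad\sum[h_{ik}^3]=s\gamma^3,\qquad\sum|h_{ik}|\le B|\gamma|,$$
with $B$ depending only on $M$.

Apply Step 1 successively to the $h_{ik}$, with $c=k\delta_i$. Only finitely many steps affect a given compact time interval. Since $\xi\cdot\eta=0$, each step changes $u\cdot\eta$ only by $o(1)$. So, if the frequencies are large enough, $|\zeta|\le2\delta_i$ on the support of $h_{ik}$. Moreover all intermediate velocities are bounded by $|u|+B|\gamma|+1$, independently of the $\delta_i$.

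The terms of (4.1) and (4.2) containing $\zeta$ or $\mathcal E$ are therefore $O(\delta_i)$, and at most four steps contribute such terms at any point. The vector $(R\xi)^\perp$ changes only by these terms and by $o(1)$. Choose first the $\delta_i$ small, and then the frequencies successively large. Summing (4.1) and (4.2) proves the lemma. ∎

The error containing $(R\xi)^\perp$ vanishes when $\xi$ is an eigenvector of $R$. So we first make the stress isotropic, and only then remove $F$.

**Lemma 4.3.** *Let $(u,R,F)$ be a state, $\rho(t)>0$ a smooth function with $R>2\rho I$, and $\delta$ a gauge. There is a $\delta$-close state with $|R'-\rho I|+|F'|\le\delta$. There are constants $c_d\in(0,1)$ and $C_d$ such that, if also*
$$|R-4\rho I|\le c_d\rho,\qquad|F|\le\rho^{3/2},\tag{4.3}$$
*then one can achieve $|u'-u|\le C_d\rho^{1/2}$.*

*Proof.* Every positive definite matrix has a neighbourhood in which all matrices have positive coordinates in some fixed basis of the form $\xi_j\otimes\xi_j$, with $\xi_j$ rational. A partition of unity then gives Nash's decomposition
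$$R-2\rho I=\sum_j\gamma_j^2\,\xi_j\otimes\xi_j ,$$
with smooth $\gamma_j$, locally finite in time. Put $\Sigma=\sum|\gamma_j|$. Under (4.3) one fixed basis suffices, and $\Sigma\le C\rho^{1/2}$.

Let $\varepsilon\le\min(\rho^{1/2},\rho,\rho^{3/2})$ be a gauge. Apply Lemma 4.2 to each $(\gamma_j,\xi_j)$, $j\ge1$, with $s=0$ and tolerance $2^{-j}\varepsilon$. Every intermediate stress has norm at most $|R|+\rho$. So we get a state with
$$|u_1-u|\le C\Sigma+\varepsilon,\qquad|R_1-2\rho I|\le\varepsilon,\qquad|F_1|\le|F|+C\Sigma(|R|+\rho)+\rho^{3/2}.$$
Thus $2\rho^{-3/2}|F_1|\le M$ for a gauge $M$ that does not depend on $\varepsilon$. Under (4.3), $M$ can be taken to be a dimensional constant.

Now apply Lemma 4.2 for each of the $d$ coordinate vectors $\xi$, with $\gamma=\rho^{1/2}$, $s=2\rho^{-3/2}F_1\cdot\xi$ and tolerance $\varepsilon$. The stress stays within $(d+1)\varepsilon$ of a diagonal matrix, so $|(R\xi)^\perp|\le(d+1)\varepsilon$ at each step. Hence
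$$|R'-\rho I|+|F'|\le C(1+B\rho^{1/2})\varepsilon,\qquad|u'-u_1|\le d(B\rho^{1/2}+\varepsilon).$$
Since $B$ does not depend on $\varepsilon$, a small enough $\varepsilon$ proves the lemma. ∎

*Proof of Proposition 4.1.* By the assumption on $\int D$, we can solve a divergence equation for $\bar F$ so that $(\bar u,\bar R,\bar F)$ is a state. Choose a smooth $\rho_0(t)>0$ with $\bar R>2\rho_0I$, and put $\rho_n=4^{-n}\rho_0$.

Apply Lemma 4.3 for $n=0,1,\dots$, with $\rho=\rho_n$ and tolerance $\min(2^{-n-1}\delta,\ c_d\rho_{n+1},\ \rho_{n+1}^{3/2})$. Condition (4.3) holds for every $n\ge1$. So the velocities converge locally uniformly to some $v$, while $R$ and $F$ tend to $0$. Passing to the limit in the definition of a state proves the proposition. The pressure $p$ differs from $p[v]$ by a function of time, which does not affect $\mathcal D(v)$. ∎

## 5. After the branching time

We prove Theorem A(2). Suppose that $T_*<\infty$, and put $v_*=v(T_*)$ and $E_*=\|v_*\|^2\le E_0$. In this section time is measured from $T_*$. In particular $K(t)>0$ for $t>0$.

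*Step 1: a flow with spare energy.* We claim that there are an $E_*$-flow $(u,U)$ from $v_*$ and a positive nondecreasing function $k$ with
$$\int\operatorname{tr}U(t)\le E_0-k(t)\qquad\text{for a.e. }t>0.$$
If $E_*<E_0$, take any $E_*$-flow and $k=E_0-E_*$.

If $E_*=E_0$, take for each $n\ge1$ a flow attaining $K(2^{-n})$, and restart it at time $2^{-n}$. It passes through $v_*$, and after the restart its total trace is at most $E_0-K(2^{-n})$. Average these flows with weights $c_n=1/(n(n+1))$. This proves the claim with
$$k(t)=\sum_{2^{-n}\le t}c_nK(2^{-n}).\tag{5.1}$$

In both cases set $\beta(t)=k(t/2)/4$. Given $D$ as in the theorem, put $E(t)=E_0-2\int_0^t\!\int D$. Then $E(t)\ge E_0-2\beta(t)$ and $E(0+)=E_0$.

*Step 2: smoothing.* Take a locally finite partition of unity $\chi_j\in C_c^\infty(0,\infty)$. Let $(u^j,U^j)$ be the space-time mollification of $(u,U)$ at a scale $\ell_j<\frac12\min\operatorname{supp}\chi_j$. Put
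$$\bar u=\sum\chi_ju^j,\qquad f=\sum\chi_j'u^j=\sum\chi_j'(u^j-u).$$
The field $f$ is smooth, divergence-free and of zero mean. For a smooth $\varepsilon(t)>0$, define
$$\bar U=\sum\chi_jU^j-\mathcal Rf+(\mathcal Rf:\mathcal Rf+\varepsilon^2)^{1/2}I .$$
Then $\partial_t\bar u+\mathbb P\operatorname{div}\bar U=0$, and $\bar U>\bar u\otimes\bar u$ by Jensen's inequality.

The flow $u$ is continuous in $H^{-1}$, and $\mathcal R:H^{-1}\to L^2$ is bounded. So for small enough $\ell_j$ and $\varepsilon$,
$$\|\bar u(t)-u(t)\|_{H^{-1}}\le t,\qquad\bar E(t):=\int\operatorname{tr}\bar U(t)\le\min\{E_*+t,\ E_0-3\beta(t)\}.$$
In particular $\bar E<E$. As $t\downarrow0$ we have $\bar u\rightharpoonup v_*$ and $\|\bar u\|^2\le\bar E\le E_*+t$. Hence $\bar u\to v_*$ in $L^2$ and $\operatorname{tr}\bar U\to|v_*|^2$ in $L^1$.

*Step 3: matching the energy density.* If $T_*>0$, weak lower semicontinuity gives a sequence $t_n\uparrow0$ and a probability measure $\nu$ with
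$$|v(t_n)|^2\rightharpoonup|v_*|^2+(E_0-E_*)\nu .\tag{5.2}$$
If $T_*=0$, then $E_*=E_0$, and we let $\nu$ be Lebesgue measure. Put
$$\bar R=\bar U-\bar u\otimes\bar u+\tfrac1d(E-\bar E)(e^{t\Delta}\nu)\,I .$$
The last term is absorbed by the pressure. The hypotheses of Proposition 4.1 hold, with $2\int\bar e=E$. As $t\downarrow0$, the density $2\bar e(t)$ tends to the right side of (5.2).

*Step 4: conclusion.* Apply Proposition 4.1 with $\delta(t)=t$. We obtain a continuous solution for $t>0$, with $\|v(t)\|^2=E(t)$ and $\mathcal D(v)=D$. As $t\downarrow0$ we have $v(t)\rightharpoonup v_*$, and $|v(t)|^2$ tends to the right side of (5.2). Joined to the solution of Section 3, it is an admissible solution. If $T_*=0$, it is strongly continuous at $0$, because $E(0+)=E_0$.

It remains to check the balance across $T_*$ when $T_*>0$. Let $\phi\in C_c^\infty(\mathcal O(v))$. On each side of $t=0$, the function $\int\phi|v|^2/2$ is continuous and has the integrable derivative $\mathcal F(t,v)-\mathbf 1_{t>0}\int D\phi$. So it has one-sided limits at $0$, and they agree by (5.2). Hence $\mathcal D(v)=D\mathbf 1_{t>0}$ on all of $\mathcal O(v)$.

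Since $\|v(t)\|>\|\bar u(t)\|$, the function $\frac12\|v(t)-\bar u(t)\|_{H^{-1}}$ is a gauge. Use it as the next $\delta$ and repeat. This gives infinitely many solutions, pairwise different at every $t>0$.

Finally, let $\chi(s)=e^{-1/(s-1)}$ for $s>1$, and $\chi(s)=0$ otherwise. The formula
$$\int_0^tD=\sum_{n\ge1}c_n\,\beta(2^{-n})\,\chi(2^nt)\le\beta(t)\tag{5.3}$$
defines an allowed, smooth and positive $D=D(t)$. Theorem A is proved. ∎

## 6. Rough data branch at once

We prove Theorem B(1). Fix $b>\kappa$ with $(d-2)b<1$. Then fix $\theta\in(0,1)$ with
$$\theta(2db+1)<2(b-\kappa).\tag{6.1}$$
Let $(u,r)$ be a damped flow from $v_0$ with $E=E_0+\varepsilon$, where $0<\varepsilon\le1$. Write $\lambda(t)=\lambda(u(t))$. No constant below depends on $\varepsilon$.

**Lemma 6.1.** *There is $\tau_0\in(0,1)$ such that, for $\tau\le\tau_0$, the inequality $r(\tau)\ge\tau^b$ implies $r(\tau^{1-\theta})\ge\tau^{(1-\theta)b}$.*

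The idea is that slow growth of $r$ forces small strain at some time. We carry this information back to time $\tau$ by Kelvin's theorem, and from there to time $0$ by a smooth Euler flow. The result is a Lipschitz approximation of $v_0$ better than the hypothesis allows.

*Proof.* Put
$$M=\tau^{-\theta},\qquad\ell=\tau^{2b+1},\qquad4\mu=\theta\big(1-(d-2)b\big)>0 .$$
Fix $q>\max(d,4)$ with $(2b+1)d/q\le\mu$, so that $\ell^{-d/q}\le\tau^{-\mu}$.

Suppose that $r(\tau)\ge\tau^b$ but $r(M\tau)<(M\tau)^b$. By Lemma 2.2,
$$\int_\tau^{M\tau}\lambda\le b\log M,\qquad\int\operatorname{tr}R(t)\le E-\|u(t)\|^2\le(M\tau)^{2b}\quad\text{for a.e. }t\le M\tau .\tag{6.2}$$
So for small $\tau$ there is $t_1\in(\tau,M\tau)$ with
$$\lambda(t_1)\le\frac{C\log M}{M\tau},\qquad E-\|u(t_1)\|^2\le(M\tau)^{2b}.$$

*Step 1: mollification.* The field $a=u_\ell$ solves $\partial_ta+\mathbb P\operatorname{div}(a\otimes a+S)=0$, where
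$$0\le S=R_\ell+\big((u\otimes u)_\ell-a\otimes a\big).$$
The bracket is bounded by an average of $|u(\cdot+h)-u|^2$ over $|h|\le\ell$. Since $q'\le4/3$, its $L^{q'}$ norm is at most $C\ell\|u\|\|\nabla u\|_{L^4}\le C\ell\lambda$. Also $\|R_\ell\|_{L^{q'}}\le C\ell^{-d/q}(M\tau)^{2b}$. Therefore
$$\int_\tau^{t_1}\|S\|_{L^{q'}}\le C\tau^{-\mu}(M\tau)^{2b+1}.\tag{6.3}$$

*Step 2: transporting the vorticity backwards.* On $[\tau,t_1]$ solve the linear problem
$$\partial_ty_i+a_k\partial_ky_i+y_k\partial_ia_k+\partial_i\pi=0,\qquad\operatorname{div}y=0,\qquad y(t_1)=a(t_1).$$
To do so, solve the equation without $\pi$ along characteristics and apply $\mathbb P$. This works because the operator acting on $y$ maps gradients to gradients.

The vorticity $\Omega_{ij}=\partial_iy_j-\partial_jy_i$ satisfies
$$(\partial_t+a\cdot\nabla)\Omega_{ij}+\partial_ia_k\,\Omega_{kj}+\partial_ja_k\,\Omega_{ik}=0 .$$
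Let $s_1,\dots,s_d\ge-\lambda$ be the eigenvalues of $\nabla^sa$ at a point. They sum to zero, so $s_i+s_j\le(d-2)\lambda$ for $i\ne j$. In an eigenbasis,
$$\tfrac12(\partial_t+a\cdot\nabla)\sum\Omega_{ij}^2=-\sum(s_i+s_j)\Omega_{ij}^2\ge-(d-2)\lambda\sum\Omega_{ij}^2 .$$
The flow of $a$ preserves volume. Using (6.2), (2.1) and the Calderón–Zygmund inequality, we get for $\tau\le t\le t_1$ and small $\tau$
$$\|\nabla y(t)\|_{L^q}\le CM^{(d-2)b}\lambda(t_1)\le C\tau^{-1+4\mu}\log M\le\tau^{-1+3\mu}.\tag{6.4}$$

*Step 3: $y$ stays close to $a$.* Let $Z=G(a,y)\ge\|a-y\|^2$. The two equations give
$$\frac d{dt}\langle a,y\rangle=\int S:\nabla y-\int a_iy_k\partial_ia_k,\qquad\frac d{dt}\|y\|^2=-2\int y_iy_k\partial_ia_k .$$
Since $\int(a-y)_i\,a_k\partial_ia_k=0$, it follows that
$$-Z'=2\int(a-y)\otimes(a-y):\nabla^sa+2\int S:\nabla y\le2(d-1)\lambda Z+C\|S\|_{L^{q'}}\|\nabla y\|_{L^q}.$$
At the final time,
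$$Z(t_1)=E-\|a(t_1)\|^2\le(M\tau)^{2b}+C\ell\lambda(t_1)\le C(M\tau)^{2b}.$$
Gronwall's inequality and (6.2)–(6.4) now give
$$Z(\tau)\le CM^{2(d-1)b}\cdot M(M\tau)^{2b}=C\tau^{2b-\theta(2db+1)}.\tag{6.5}$$

*Step 4: back to time zero.* Put $w=y(\tau)_\ell$. The mollifier is even, so $\langle u(\tau),w\rangle=\langle a(\tau),y(\tau)\rangle$. Hence $G(u(\tau),w)\le Z(\tau)$, and in particular $\|w\|\le C$. With $\alpha=d/q$, (6.4) gives
$$\|w\|_{C^{1,\alpha}}\le C+C\ell^{-2d/q}\tau^{-1+3\mu}\le C\tau^{-1+\mu}.$$
By (2.2), for small $\tau$ there is a smooth Euler solution $Y$ on $[0,\tau]$ with $Y(\tau)=w$ and $\|\nabla Y\|_{L^\infty}\le1/\tau$. Lemma 2.1(3), used backwards in time, and (6.5) give
$$c^2\tau^{2\kappa}\le A(1/\tau)^2\le\|v_0-Y(0)\|^2\le e^2G(u(\tau),w)\le C\tau^{2b-\theta(2db+1)}.$$
For small $\tau$ this contradicts (6.1). ∎

*Proof of Theorem B(1).* Let $0<t\le\tau_0$ and $\tau_n=t^{(1-\theta)^{-n}}$. For large $n$ we have $r(\tau_n)\ge r(0)=\sqrt\varepsilon\ge\tau_n^b$. Applying Lemma 6.1 $n$ times gives $r(t)\ge t^b$. Hence $\|u(t)\|^2\le E_0+\varepsilon-t^{2b}$.

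Let $\varepsilon\to0$ and use Lemma 2.1(2). We obtain
$$K(t)\ge t^{2b}\qquad(0<t\le\tau_0).$$
So $T_*=0$. For the dissipation defined by (5.1) and (5.3), this gives $\int_0^tD\ge c_b\,t^{2b}/\log^4(1/t)$ for small $t$. That $D$ does not depend on $b$, and $b$ may be arbitrarily close to $\kappa$. ∎

*Proof of Theorem B(2).* Fix $\mu\in(0,\frac12)$ and let $t$ be small. Put $L=t^{-1+2\mu}$, and choose $w\in H$ with $\|\nabla w\|_{L^\infty}\le L$ and $\|v_0-w\|\le CL^{-\kappa}$. With $\ell=t^{\kappa+1}$ and $\alpha=\mu/(\kappa+1)$,
$$\|w_\ell\|_{C^{1,\alpha}}\le Ct^{-1+\mu},\qquad\|v_0-w_\ell\|\le CL^{-\kappa}.$$
By (2.2), the Euler solution $Y$ from $w_\ell$ has $\|\nabla Y\|_{L^\infty}\le1/t$ on $[0,t]$. Lemma 2.1(3) with $E=E_0$ gives
$$E_0-\|v(t)\|^2\le G(v(t),Y(t))\le e^2\|v_0-w_\ell\|^2\le Ct^{2\kappa(1-2\mu)}.$$
Since $\mu$ is arbitrary, this proves the claim. ∎

## 7. Applications and an obstruction

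*Proof of Corollary C.* It suffices to verify the hypothesis of Theorem B(1). If $w$ is $L$-Lipschitz, then
$$\|v_0-w\|_{L^2(B_r(x))}\ge|B_r|^{1/2}\big(\operatorname{osc}(x,r)-Lr\big).\tag{7.1}$$

**(b)** Choose $r$ with $Lr=cr^\alpha/2$. Then (7.1) gives the hypothesis with $\kappa=(1+\alpha)/(1-\alpha)$.

**(a)** Let $\omega=\operatorname{curl}v_0$. Suppose that $|\omega|$ charges a set $X$, which we may take closed, of upper box dimension less than $s'$, where $1<s'<s<2$. Cover $X$ by $C2^{ns'}$ balls of radius $2^{-n-1}$. This shows that
$$|\omega|\big(\{x\in X:\ |\omega|(B_{2^{-n}}(x))<2^{-ns}\}\big)\le C2^{-n(s-s')}.$$
By the Borel–Cantelli lemma and Besicovitch's differentiation theorem, there is $x\in X$ such that $|\omega|(B_r(x))\ge cr^s$ for all small $r$, and $\omega(B_r(x))/|\omega|(B_r(x))$ tends to $1$ or to $-1$. Testing $\omega$ with $(r-|\cdot-x|)_+$ gives
$$c'r^{s+1}\le\Big|\int_0^r\omega(B_\varrho(x))\,d\varrho\Big|\le|B_r|\operatorname{osc}(x,r).$$
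So (b) applies with $\alpha=s-1$.

**(c)** In any dimension, suppose that $\mathcal H^s(J)>0$ with $s<d$. For some $n$, the set
$$J_n=\{x:\ \operatorname{osc}(x,r)\ge1/n\text{ for all }r\le1/n\}$$
has positive $s$-dimensional Hausdorff content. So a maximal disjoint family of balls of radius $r$ centred in $J_n$ has at least $cr^{-s}$ members. Taking $r=1/(2nL)$ and summing the squares of (7.1) gives $\kappa=(d-s)/2$. For $d=3$ and $s>1$ this is less than $1$.

**(d)** We have $2A(L)\ge cr^\alpha-Lr$ for all small $r$. This gives $\kappa=\alpha/(1-\alpha)$. The condition $(d-2)\kappa<1$ is then equivalent to $\alpha<1/(d-1)$.

**(e)** Let $g$ satisfy the hypothesis of Theorem B(1) with exponent $\kappa$, and let $f\in H$ be arbitrary. Fix $\kappa'>\kappa$ with $(d-2)\kappa'<1$, and put
$$S_n=\{s\in\mathbb R:\ A_{f+sg}(2^n)<2^{-n\kappa'}\}.$$
If two points of $S_n$ are at distance $h\in(0,1]$, then $hA_g(2^{n+1}/h)\le2^{1-n\kappa'}$. For large $n$ this gives $h^{1+\kappa}\le C2^{-n(\kappa'-\kappa)}$. By Borel–Cantelli on each unit interval, almost every $s$ lies in only finitely many $S_n$. For such $s$, the field $f+sg$ satisfies the hypothesis with exponent $\kappa'$.

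The set of data satisfying the hypothesis is Borel, because $A(L)$ is continuous in the datum. So it is prevalent in each listed space that contains such a $g$. For $H$ and $C^\alpha$, take $g=\sum_{k\ge1}2^{-k\alpha}\cos(2\pi2^kx_2)\,e_1$ and use (d). For $W^{1,q}(\mathbb T^2)$, take $g=|\sin\pi x_2|^\alpha e_1$ with $1-1/q<\alpha<1$ and use (b). ∎

Mollification gives $A(L)\le CL^{-\alpha/(1-\alpha)}$ for $v_0\in C^\alpha$, and $A(L)\le CL^{-1/2}$ for $v_0\in BV\cap L^\infty$. These match the lower bounds in (d) and in (c) with $s=d-1$. Theorem B then gives the sharp exponents stated after Corollary C.

**Proposition 7.1.** *For every $d\ge2$ there is $v_0\in H$ with exactly one admissible solution $v$, and this solution has $\mathcal O(v)=\emptyset$.*

*Proof.* We use a Baire argument as in [G]. In $L^2(\mathbb T)$ the sets
$$\mathcal G_n=\bigcup_{g\in C^\infty}\big\{f:\ \|f-g\|<n^{-1}e^{-n\|g'\|_{L^\infty}}\big\}$$
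are open and dense. For each interval $X$ with rational endpoints, the set $\{f:\|f\|_{L^3(X)}\le n\}$ is closed and nowhere dense. So some $f\in\bigcap_n\mathcal G_n$ is in $L^3$ on no interval.

Let $v_0=f(x_2)e_1$, which is a stationary solution. Let $v$ be any admissible solution with this datum. Compare it, by Lemma 2.1(3), with the smooth stationary solution $g(x_2)e_1$ given by $f\in\mathcal G_n$. This yields $\|v(t)-v_0\|\le2/n$ for $t\le n$. Hence $v\equiv v_0$, which is nowhere locally in $L^3$. ∎
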